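\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\SS}{\mathcal S}
\newcommand{\Pl}{\mathrm{Pl}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Central $L$-values at Almost Every Prime Level]{Non-vanishing of Central $L$-values for Maass and Holomorphic Forms of Almost Every Prime Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study newforms $f$ of prime level $q$, either Maass forms with spectral parameter in a fixed interval or holomorphic forms of a fixed weight. For all but $O(Q^{1-\delta})$ primes $q\leqslant Q$, we evaluate the first and second moments at the central point with a mollifier of length $q^{\theta}$, for any $\theta<\frac{93}{98}$. The classical range is $\theta<\frac12$. It follows that, at these levels, $L(\frac12,f)\neq0$ for at least $65.4\%$ of the even forms and $L'(\frac12,f)\neq 0$ for at least $95.8\%$ of the odd forms. The proof combines the Kuznetsov formula weighted by the root number, large values of Dirichlet polynomials, and the recently established zero-free half-plane for Dirichlet $L$-functions.
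\end{abstract}

\maketitle

\section{Introduction}

In a natural family of cusp forms on $\mathrm{PGL}_2$, one expects $L(\frac12,f)\neq0$ for almost all even forms and $L'(\frac12,f)\neq0$ for almost all odd forms. Here even and odd refer to the root number $\epsilon_f=\pm1$.

For holomorphic forms of large prime level, after the work in \cite{Duke,KM,Van}, Iwaniec and Sarnak \cite{IS} obtained the proportion $\frac12$ of the even forms. Kowalski, Michel and VanderKam \cite{KMV} obtained $\frac78$ of the odd forms. For Maass forms in the spectral aspect, a positive proportion is due to S.~Liu \cite{Liu} and the proportion $\frac12$ to Balkanova, Huang and S\"odergren \cite{BHS}. S.-C.~Liu and Qi \cite{LQ} recovered the latter from the Kuznetsov formula and obtained $\frac13$ over imaginary quadratic fields of class number one. At level one, Jin \cite{Jin} has recently proved non-vanishing for all even holomorphic eigenforms, by a $2$-adic argument.

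The number $\frac12$ comes from a mollifier whose length is the square root of the conductor. It is a well-known barrier: Iwaniec and Sarnak showed that passing it, in a slightly quantitative form, rules out Landau--Siegel zeros. Even on the Generalized Riemann Hypothesis (GRH), the proportions of Iwaniec, Luo and Sarnak \cite{ILS} are only about $\frac9{16}$ and $\frac{15}{16}$. With GRH and a smooth average over all square-free levels, Chandee, Li and Milinovich \cite{CLM} reach $69.8\%$ and $97.8\%$.

The preprint \cite{OAI} proves that Dirichlet $L$-functions have no zeros in $\Re s>\frac78$. We show that this result carries one far beyond the barrier, and beyond the conditional proportions of \cite{ILS}, for almost every individual prime level. Nothing is assumed about the zeros of $L(s,f)$. The argument has two steps.

\begin{itemize}
\item[(1)] Since $L(\frac12,f)^2=\epsilon_fL(\frac12,f)^2$, the second moment can be computed from the trace formula weighted by $\epsilon_f$ alone. At level one this observation is Motohashi's \cite[\S 3.3]{Mot}; see the discussion in \cite{LQ}. At level $q$ it leads to Kloosterman sums $S(n\bar q,\pm1;c)$, with $c$ essentially at most the length of the mollifier. We expand them in Dirichlet characters, as in \cite{ILS}, so that $q$ appears only through $\chi(q)q^{it}$.
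\item[(2)] We sum the absolute value of the error over $q$. This gives the mean of a product of five Dirichlet polynomials, for which the large sieve misses the required bound by an arbitrarily small power. We show that near-equality in the large sieve is incompatible with Huxley's large values theorem \cite{Hux} and Heath-Brown's identity \cite{HB}. The half-plane ensures that every M\"obius or smooth factor has some cancellation.
\end{itemize}

Averaging over the level to lengthen the mollifier is an idea that goes back to \cite{IS}. Our sum over $q$ has arbitrary coefficients, so no summation formula can be applied to it.

\subsection*{Statement of Results}

For a prime $q$, let $\mathscr B_q$ be one of the following sets of normalized newforms on $\Gamma_0(q)$.
\begin{itemize}
\item[(M)] The Maass newforms with $f(-\bar z)=\kappa f(z)$, for a fixed $\kappa=\pm1$. The Laplace eigenvalue of $f$ is $\frac14+t_f^2$. Let $h$ be a finite real linear combination of the functions $e^{-lt^2}$, $l=1,2,\dots$, and put $\Pl(h)=\int_{-\infty}^\infty h(t)\,t\tanh(\pi t)\,dt$.
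\item[(H)] The holomorphic newforms of a fixed even weight $k\geqslant2$. Here $\kappa=i^k$, the weight function $h(t_f)$ is a constant $h$, and $\Pl(h)=h$.
\end{itemize}
We write $\sumh$ for summation over $\mathscr B_q$ with the harmonic weight
\[
\omega_f=\frac{c_0}{q\,L(1,\Sym^2f)},
\]
where the constant $c_0>0$ is fixed by the normalization of \eqref{eq:plain}.

Let $Y(f)$ be a fixed real polynomial in finitely many Hecke eigenvalues $\lambda_f(p)$, and let $\ST(Y)$ be its integral against the product of the Sato--Tate measures. Its only purpose is the later removal of $\omega_f$.

Let $Q\leqslant q\leqslant2Q$ and $\LL=\log Q$. Write $1/L(s,f)=\sum\mu_f(m)m^{-s}$. For a real $P\in C_c^\infty(\mathbb R)$ supported in $(-\infty,\theta]$, define
\[
M(f)=\sum_{m}\frac{\mu_f(m)}{\sqrt m}P\Big(\frac{\log m}{\LL}\Big).
\]
For $j=0,1$ and $\nu=0,1,2$, the mollified moments are
\[
\mathscr M_{\nu,j}(q)=\sumh_{\epsilon_f=(-1)^j}h(t_f)Y(f)\Big(\LL^{-j}L^{(j)}(\tfrac12,f)M(f)\Big)^\nu .
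\]
Finally, put $\ell_j=-\int_0^\infty(x+\frac12)^jP'(x)\,dx$, $k_0=\frac12$ and $k_1=\frac1{24}$.

\begin{thm}\label{thm:moments}
Let $\frac12<\theta<\frac{93}{98}$ and $\mathfrak m=\Pl(h)\ST(Y)$. There is $\delta=\delta(\theta)>0$ such that, as $Q\to\infty$,
\begin{gather*}
\mathscr M_{0,j}(q)=\frac{\mathfrak m}2+o(1),\qquad \mathscr M_{1,j}(q)=\frac{\mathfrak m}2\,\ell_j+o(1),\\
\mathscr M_{2,j}(q)=\frac{\mathfrak m}2\Big(\ell_j^2+k_j\int_0^\infty P'(x)^2dx\Big)+o(1),
\end{gather*}
uniformly for all but $O(Q^{1-\delta})$ primes $q\in[Q,2Q]$.
\end{thm}

In case (M), fix $0\leqslant T_1<T_2$ and let $\mathscr F_q=\{f\in\mathscr B_q:T_1\leqslant t_f\leqslant T_2\}$. In case (H), let $\mathscr F_q=\mathscr B_q$. Let $\mathscr F_q^\pm$ be the subset on which $\epsilon_f=\pm1$. Our main result counts forms without any weight.

\begin{thm}\label{thm:main}
For every $\eps>0$ there is $\delta>0$ such that all but $O(Q^{1-\delta})$ primes $q\leqslant Q$ satisfy
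\begin{align*}
\#\{f\in\mathscr F_q^+:L(\tfrac12,f)\neq0\}&\geqslant\Big(\frac{93}{142}-\eps\Big)\#\mathscr F_q^+,\\
\#\{f\in\mathscr F_q^-:L'(\tfrac12,f)\neq0\}&\geqslant\Big(1-\Big(\frac{49}{142}\Big)^3-\eps\Big)\#\mathscr F_q^-.
\end{align*}
\end{thm}

The two constants are $0.6549\ldots$ and $0.9589\ldots$.

Suppose that $f$ has weight $2$ and that $L(s,f)$ vanishes to order $j\leqslant1$ at the centre. By Gross--Zagier \cite{GZ} and Kolyvagin--Logachev \cite{KL}, the quotient $A_f$ of $J_0(q)$ then has analytic and Mordell--Weil rank $j\dim A_f$, and finite Tate--Shafarevich group. The two root numbers are equidistributed, so we obtain the following.

\begin{cor}
There is $\delta>0$ such that, for all but $O(Q^{1-\delta})$ primes $q\leqslant Q$:
\begin{itemize}
\item[(1)] $J_0(q)$ has a quotient of dimension at least $0.327\dim J_0(q)$ with finitely many rational points;
\item[(2)] $\operatorname{rank}J_0(q)(\mathbb Q)\geqslant0.479\dim J_0(q)$;
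\item[(3)] $J_0(q)$ has a quotient of dimension at least $0.806\dim J_0(q)$ which satisfies the rank part of the Birch and Swinnerton-Dyer conjecture and has finite Tate--Shafarevich group.
\end{itemize}
\end{cor}

The constants given by \cite{IS,KMV}, for every large prime, are $\frac14$, $\frac7{16}$ and $\frac{11}{16}$, up to $\eps$. The conjectured ones are $\frac12$, $\frac12$ and $1$.

We make three remarks on the scope of these results. First, they depend on \cite{OAI}, quoted as Theorem \ref{thm:QRH}. Any fixed zero-free half-plane would give the same constants. Second, on the Lindel\"of hypothesis for Dirichlet $L$-functions, in the conductor and $t$ aspects together, the proof allows every $\theta<1$ and gives the proportions $\frac23$ and $\frac{26}{27}$; see the end of \S\ref{sec:mean}. Third, we prove nothing about the exceptional primes, and we work only over $\mathbb Q$.

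\subsection*{Notation}

The letter $q$ denotes a prime in $[Q,2Q]$. We fix $\theta\in(\frac12,1)$ and put
\[
\eta=(1-\theta)/100,\qquad U=Q^\eta .
\]
In estimates, $\eps>0$ is arbitrarily small, $A$ is a large constant, and $\delta>0$ depends only on $\theta$. All three may change from line to line. Implied constants may depend on them and on the fixed data. Negligible means $O(Q^{-A})$ for every $A$.

\part{Preliminaries}

\section{Automorphic Forms and Trace Formulae}

\subsection{$L$-functions}

The gamma factor of $L(s,f)$ is $\gamma(s,t_f)$, where
\[
\gamma(s,t)=\pi^{-s}\prod_\pm\Gamma\Big(\frac{s\pm it}2+\frac{1-\kappa}4\Big)\quad\text{or}\quad(2\pi)^{-s}\Gamma\Big(s+\frac{k-1}2\Big)
\]
in case (M) or (H). Put $G(\alpha,t)=\gamma(\frac12+\alpha,t)/\gamma(\frac12,t)$ and
\[
\Lambda_f(a)=q^{\alpha/2}G(\alpha,t_f)L(\tfrac12+\alpha,f),\qquad\alpha=a/\LL .
\]
This function is entire and bounded in vertical strips. It satisfies $\Lambda_f(-a)=\epsilon_f\Lambda_f(a)$, and $\kappa\epsilon_f$ is the Fricke eigenvalue of $f$. Hence, for $j=0,1$,
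\begin{equation}\label{eq:parity}
\Lambda_f^{(j)}(0)=\begin{cases}\LL^{-j}L^{(j)}(\frac12,f),&\text{if }\epsilon_f=(-1)^j,\\0,&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Bessel Integrals}

In case (M), a \emph{test function} is an even function which is holomorphic and $O(e^{-(\Re t)^2/2})$ in some strip $|\Im t|<S$ with $S>\frac12$. Our estimates depend only on the constants in this bound on the strips $|\Im t|\leqslant\rho$ with $\rho<\frac12$. In case (H), a test function is a constant. In particular, for $h$ as in the Introduction, all estimates are uniform for the test functions
\[
h(t)\prod_{i\leqslant\nu}G(\alpha_i,t),\qquad 0<\Re\alpha_i\leqslant A .
\]

Given a test function $h$, define for $x>0$, in case (M),
\begin{align*}
H^+(x)&=2\pi i\kappa\int_{-\infty}^\infty h(t)J_{2it}(4\pi\sqrt x)\frac{t\,dt}{\cosh\pi t},\\
H^-(x)&=4\int_{-\infty}^\infty h(t)K_{2it}(4\pi\sqrt x)\,t\sinh(\pi t)\,dt .
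\end{align*}
In case (H) put $H^+(x)=2\pi hJ_{k-1}(4\pi\sqrt x)$ and $H^-=0$. Let $\wt H^\pm(w)=\int_0^\infty H^\pm(x)x^{w-1}dx$ for $0<\Re w<\frac14$, and let $\wt H=\wt H^++\wt H^-$.

\begin{lem}\label{lem:Mellin}
The functions $\wt H^\pm(w)$ are holomorphic for $-\frac12<\sigma=\Re w<1$, and
\[
\wt H^\pm(w)\ll(1+|w|)^{2\sigma-1}
\]
locally uniformly in $\sigma$. Moreover $\wt H(\frac12)=\Pl(h)$ and $H^\pm(x)\ll x^{1/2-\eps}$.
\end{lem}

\begin{proof}
In case (H) we have $\wt H^+(w)=h(2\pi)^{1-2w}\Gamma(\frac{k-1}2+w)/\Gamma(\frac{k+1}2-w)$, and Stirling's formula applies. In case (M), the Mellin transforms of $J$ and $K$ and the reflection formula give
\begin{align*}
\wt H^+(w)&=i\kappa(2\pi)^{1-2w}\int h(t)\frac{\Gamma(w+it)}{\Gamma(1-w+it)}\frac{t\,dt}{\cosh\pi t},\\
\wt H^-(w)&=2(2\pi)^{-2w}\int h(t)\Gamma(w+it)\Gamma(w-it)\,t\sinh(\pi t)\,dt\\
&=\frac{i(2\pi)^{1-2w}}{\cos\pi w}\int h(t)\frac{\Gamma(w+it)}{\Gamma(1-w+it)}\,t\,dt .
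\end{align*}
In the first and third integrals, move the contour to $\Im t=-\rho$ with $\rho<\frac12$. They are then holomorphic for $\sigma>-\rho$, and the gamma quotient is $\ll e^{4|t|}(1+|w|)^{2\sigma-1}$. The second integral shows that $\wt H^-$ is regular at $\frac12$, with value $\Pl(h)$. Also $\wt H^+(\frac12)=0$, as its integrand is odd. The bound for $H^\pm$ follows by Mellin inversion on $\sigma=-\frac12+\eps$.
\end{proof}

\subsection{The Trace Formula with and without Root Number}

\begin{prop}\label{prop:trace}
Let $h$ be a test function. For $q\nmid n$ we have
\begin{equation}\label{eq:plain}
\sumh_f h(t_f)\lambda_f(n)=\delta_{n,1}\Pl(h)+O(q^{-3/2+\eps}n^{1/2})+E_q'(n).
\end{equation}
For all $n\geqslant1$ we have
\begin{equation}\label{eq:twisted}
\sumh_f\epsilon_fh(t_f)\lambda_f(n)=\frac1{\sqrt q}\sum_\pm\sum_{q\nmid c}\frac{S(n\bar q,\pm1;c)}cH^\pm\Big(\frac n{qc^2}\Big)+E_q(n).
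\end{equation}
For $N\leqslant Q^3$, the error terms satisfy
\begin{equation}\label{eq:old}
\sum_{n\leqslant N,\ q\nmid n}\frac{|E_q'(n)|}{\sqrt n}\ll Q^{\eps-1}\sqrt N,\qquad \sum_q\sum_{n\leqslant N}\frac{|E_q(n)|}{\sqrt n}\ll Q^\eps\sqrt{N/Q}.
\end{equation}
\end{prop}

\begin{proof}
These are the Kuznetsov and Petersson formulae for $\Gamma_0(q)$ at the pairs of cusps $(\infty,\infty)$ and $(\infty,0)$; see \cite{DI} and \cite[Theorem 9.3]{Iwa}. In case (M) one combines the formulae with equal and opposite signs to select $\kappa$. The Kloosterman term in \eqref{eq:plain} is $\kappa\sum_\pm\sum_{q|c}c^{-1}S(n,\pm1;c)H^\pm(n/c^2)$, and we have estimated it by Weil's bound and Lemma \ref{lem:Mellin}.

The terms $E_q'$ and $E_q$ come from the cusp forms and Eisenstein series $g$ of level one. Each $g$ contributes the plane spanned by $g$ and its Fricke transform. Relative to level one, their Gram matrix is
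\[
(q+1)\begin{pmatrix}1&r\\r&1\end{pmatrix},\qquad r=\frac{\sqrt q\,\lambda_g(q)}{q+1}=o(1).
\]
Their $n$-th coefficients are $\lambda_g(n)$ and $\sqrt q\,\lambda_g(n/q)$, the latter being $0$ unless $q|n$. Inverting the matrix, we find that $g$ contributes
\[
O\big(q^{-1}|\lambda_g(n)|\big)\quad\text{and}\quad O\big(q^{-3/2}|\lambda_g(q)\lambda_g(n)|+q^{-1/2}|\lambda_g(n/q)|\big)
\]
respectively, times its weight in the level one formula. That weight decays rapidly in $t_g$. Now \eqref{eq:old} follows from the Rankin--Selberg bound $\sum_{n\leqslant x}|\lambda_g(n)|^2\ll x^{1+\eps}(1+|t_g|)^\eps$.
\end{proof}

\section{Dirichlet Characters}

\subsection{The Zero-free Half-plane}

\begin{thm}[\cite{OAI}]\label{thm:QRH}
No Dirichlet $L$-function, including $\zeta(s)$, has a zero with $\Re s>\frac78$.
\end{thm}

Littlewood's argument (the Borel--Carath\'eodory and three circles theorems) then gives, for $\chi$ modulo $c$,
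\begin{equation}\label{eq:Littlewood}
L(s,\chi)^{\pm1}\ll(c(1+|s|))^\eps,\qquad\Re s\geqslant\tfrac78+\eps .
\end{equation}
For the exponent $+1$, a neighbourhood of the pole is excluded.

\subsection{Dirichlet Polynomials}

A \emph{weight of scale} $X\geqslant\frac12$ is a smooth function $W$ supported in $[X/2,2X]$ with $x^jW^{(j)}(x)\ll_j1$. Our sums are multilinear in the weights, and our estimates use only a bounded number of derivatives, depending on $\theta$. Hence multiplying a weight by $x^{iy}$ costs a fixed power of $1+|y|$.

Let $C_1,T\geqslant1$ and $C=C_1T\leqslant Q^A$. Let $\SS$ be the set of pairs $(\chi,t)$ with $\chi$ primitive of conductor at most $C_1$ and $|t|\leqslant T$, omitting those with $\chi=1$ and $|t|\leqslant U^{1/2}$. It carries the product of counting measure and Lebesgue measure. For a weight $W$ of scale $X\leqslant Q^A$, an integer $e\leqslant Q^A$, and $z\leqslant\infty$, we call
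\[
\sum_{(n,e)=1}\frac{W(n)\chi(n)}{n^{1/2+it}}\qquad\text{and}\qquad\sum_{(n,e)=1,\ n\leqslant z}\frac{\mu(n)W(n)\chi(n)}{n^{1/2+it}}
\]
a \emph{smooth polynomial} and a \emph{M\"obius polynomial} of scale $X$.

\begin{lem}\label{lem:point}
Both are $O(Q^\eps X^{3/8})$ on $\SS$. A smooth polynomial $B$ also satisfies
\begin{equation}\label{eq:eighth}
\int_\SS|B|^8\ll Q^\eps C^2 .
\end{equation}
\end{lem}

\begin{proof}
Use Mellin inversion, or Perron's formula and partial summation, and move to the line $\frac78+\eps$ by \eqref{eq:Littlewood}. For a smooth polynomial with $\chi=1$, the pole contributes $O(X^{1/2}|t|^{-J})$ for any $J$. This is harmless since $|t|>U^{1/2}$.

For \eqref{eq:eighth}, move to the critical line instead and apply H\"older's inequality. It remains to use the classical bound
\[
\sum_{c\leqslant C_1}\ \sideset{}{^*}\sum_{\chi\,(c)}\int_{-T}^T|L(\tfrac12+it,\chi)|^8dt\ll(C_1T)^{2+\eps}.
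\]
It follows from the hybrid large sieve \cite[Theorem 9.12]{IK}, since the approximate functional equation for $L^4$ has length $(C_1T)^{2+\eps}$.
\end{proof}

\begin{lem}\label{lem:LV}
Let $D=\sum_{n\ll X}d_n\chi(n)n^{-1/2-it}$ with $d_n\ll Q^\eps$ and $X\leqslant Q^A$. Then
\begin{gather}
\int_\SS|D|^2\ll Q^\eps(C^2+X),\label{eq:MV}\\
\operatorname{meas}\{(\chi,t)\in\SS:|D|\geqslant V\}\ll Q^\eps\big(XV^{-2}+C^2XV^{-6}\big).\label{eq:LV}
\end{gather}
\end{lem}

These are the hybrid large sieve and Huxley's theorem \cite[Theorems 9.12 and 9.18]{IK}; see also \cite[Lemma 2.2]{CK}. Both hold with $C_1^2T$ in place of $C^2$. The second is stated there for well-spaced points, and one applies it to a maximal well-spaced subset.

\subsection{Kloosterman and Ramanujan Sums}

Let $r_c(n)=\sum_{e|(c,n)}e\mu(c/e)$, and let $\tau(\chi)$ be the Gauss sum. For all $c,n\geqslant1$ define
\begin{equation}\label{eq:Sq}
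S_q^\pm(n;c)=\frac1{\varphi(c)}\sum_{c=c_1c_2}\mu(c_2)r_{c_2}(n)\ \sideset{}{^*}\sum_{\chi\,(c_1)}\tau(\chi)^2\chi(\pm qc_2^2)\bar\chi(n).
\end{equation}

\begin{lem}\label{lem:Kl}
If $q\nmid c$, then
\[
S_q^\pm(n;c)=S(n\bar q,\pm1;c),\qquad S_q^\pm(n;qc)=-\frac{r_q(n)}{q-1}S(n\bar q^3,\pm1;c).
\]
If $q^2|c$, then $S_q^\pm(n;c)=0$.
\end{lem}

\begin{proof}
Expanding $e^{2\pi i\bar x/c}$ in characters $\psi$ modulo $c$ gives, for every integer $a$,
\[
S(a,1;c)=\frac1{\varphi(c)}\sum_{\psi}\tau(\psi)\sum_{x\,(c)}\psi(x)e^{2\pi iax/c}.
\]
Let $\psi$ be induced by a primitive $\chi$ modulo $c_1$, with $c=c_1c_2$. Then $\tau(\psi)=\mu(c_2)\chi(c_2)\tau(\chi)$. If this is non-zero, then $(c_1,c_2)=1$, and the inner sum factors as $\chi(c_2)\bar\chi(a)\tau(\chi)r_{c_2}(a)$. Taking $a=\pm n\bar q$ proves the first formula. The other two follow because only terms with $q\nmid c_1$ and $q^2\nmid c_2$ survive in \eqref{eq:Sq}.
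\end{proof}

\part{Analysis of the Kloosterman Terms}

\section{The Mean of Five Dirichlet Polynomials}\label{sec:mean}

\begin{prop}\label{prop:five}
Let $\theta<\frac{93}{98}$, and let $\Theta=\sum_{Q\leqslant n\leqslant2Q}\xi_n\chi(n)n^{-1/2-it}$ with $|\xi_n|\leqslant1$. Let $A_1,A_2$ be M\"obius polynomials with $z=\infty$ and scales at most $2Q^\theta$. Let $B_1,B_2$ be smooth polynomials. If $N$ is the product of these four scales, then
\[
\int_\SS|\Theta A_1A_2B_1B_2|\ll Q^{-\delta}\big(\sqrt{QN}+CQ\big)+C^2Q^{(1-\theta)/2+\eps}.
\]
\end{prop}

\begin{proof}
Apply H\"older's inequality with exponents $2,4,8,8$ to $A_1A_2$, $\Theta$, $B_1$, $B_2$. If $C\geqslant Q^\theta$, then \eqref{eq:MV} and \eqref{eq:eighth} give
\[
Q^\eps C\,(C^2+Q^2)^{1/4}C^{1/2}\ll C^2Q^{(1-\theta)/2+\eps}.
\]
From now on let $C\leqslant Q^\theta$. We prove the bound without its last term.

\emph{Step 1: reduction to exponents.} Suppose that $A_1$ has the larger of the two M\"obius scales. Let $\mu'$ be the restriction of $\mu$ to $[1,Q^{1/3}]$. On $[1,Q]$ we have Heath-Brown's identity
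\[
\mu=3\mu'-3\,\mu'*\mu'*1+\mu'*\mu'*\mu'*1*1 .
\]
Insert smooth dyadic partitions, keep the boxes that meet the support of the weight of $A_1$, and separate that weight by Mellin inversion. At the cost of a power of $\LL$, we may then replace $A_1$ by a product $\prod F_i$ of at most five factors, of the same total scale up to a constant. Each $F_i$ is a smooth polynomial, or a M\"obius polynomial of scale $\ll Q^{1/3}$.

Suppose that the bound fails for every $\delta$. The points where some factor is below $Q^{-10}$ may be discarded by trivial estimation. Split the rest according to the dyadic size of each factor. We obtain a sequence $Q\to\infty$ and subsets of $\SS$ which contribute at least $Q^{-o(1)}(\sqrt{QN}+CQ)$. After passing to a subsequence, the subsets have measure $Q^{r+o(1)}$, and $C=Q^{c+o(1)}$ with $c\leqslant\theta$. We may also assume that each factor has scale $Q^{\lambda+o(1)}$ and size $Q^{\lambda/2-y+o(1)}$ on the subset. Call $\lambda$ its \emph{length} and $y\geqslant0$ its \emph{deficit}. Both are additive in products. We name them as follows:
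\[
\begin{array}{c|cccc}&\Theta&A_i&B_i&F_i\\\hline\text{length}&1&u_i&w_i&l_i\\\text{deficit}&x&a_i&b_i&f_i\end{array}
\]
Put $u=u_1+u_2\leqslant2\theta$, and define $w,a,b$ likewise. Our supposition is that
\begin{equation}\label{eq:S}
S:=r-x-a-b+\frac{1+u+w}2\geqslant\max\Big\{\frac{1+u+w}2,\ 1+c\Big\}.
\end{equation}
By Lemma \ref{lem:LV}, any product of these polynomials, of length $\lambda$ and deficit $y$, satisfies
\begin{align}
r&\leqslant2y+\max\{0,\ 2c-\lambda\},\label{eq:mv}\\
r&\leqslant\max\{2y,\ 2c-2\lambda+6y\}.\label{eq:lv}
\end{align}
By Lemma \ref{lem:point} we have $f_i\geqslant l_i/8$, and every smooth polynomial satisfies
\begin{equation}\label{eq:8}
r\leqslant2c-4\lambda+8y .
\end{equation}

\emph{Step 2: the deficits are equal.} Add \eqref{eq:mv} for $A_1A_2$ and for $\Theta^2$, and \eqref{eq:8} for $B_1$ and $B_2$, with weights $\frac12,\frac14,\frac18,\frac18$. This gives $S\leqslant\frac{1+c}2+\max\{\frac u2,c\}$. Since $S\geqslant1+c$ and $c<1$, we deduce
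\begin{equation}\label{eq:u}
u\geqslant1+c,\qquad u_1\geqslant\frac{1+c}2>c .
\end{equation}
So \eqref{eq:mv} for $A_1A_2$ and for $\Theta B_1B_2$ reads
\[
r\leqslant2a,\qquad r\leqslant2x+2b+\max\{0,2c-1-w\}.
\]
Their average gives $S\leqslant\frac u2+\max\{\frac{1+w}2,c\}$. As $u<2$, \eqref{eq:S} forces $1+w>2c$ and
\begin{equation}\label{eq:w}
u+w\geqslant1+2c .
\end{equation}
Also $r\geqslant x+a+b$ by \eqref{eq:S}. Hence $r=2a=2x+2b$.

By \eqref{eq:w}, each $A_iB_1B_2$ has length at least $1+2c-\theta>2c$, so $r\leqslant2a_i+2b$. Adding these for $i=1,2$ gives $r\leqslant4b$. From $\Theta^2$ we have $r\leqslant4x$. All these inequalities must therefore be equalities:
\[
x=a_1=b=r/4 .
\]
In particular $b=\sum f_i\geqslant u_1/8>0$.

\emph{Step 3: partial products.} Let $F$ be a product of some of the $F_i$, possibly empty, of length $l<u_1$ and deficit $f$. The omitted factors have positive total length, hence positive total deficit, so $f<b$. Thus $r>2(x+f)$. Applying \eqref{eq:mv} and \eqref{eq:lv} to $\Theta F$, we get
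\begin{equation}\label{eq:key}
2b-2f\leqslant2c-1-l,\qquad2b+6f\geqslant2+2l-2c .
\end{equation}
The empty product gives
\begin{equation}\label{eq:empty}
2-2c\leqslant2b\leqslant2c-1,
\end{equation}
so $c\geqslant\frac34$. A M\"obius factor $F_i$ then has $4l_i\leqslant\frac43<2c$, and \eqref{eq:mv} for $F_i^4$ is exactly \eqref{eq:8}. Hence every factor satisfies
\begin{equation}\label{eq:8F}
4b\leqslant2c-4l_i+8f_i .
\end{equation}

If exactly one $l_i$ is positive, then \eqref{eq:8F} and \eqref{eq:u} give $4b\geqslant4u_1-2c\geqslant2$. This contradicts \eqref{eq:empty}. If exactly two are positive, adding \eqref{eq:8F} for them gives $u_1\leqslant c$. This contradicts \eqref{eq:u}.

We can therefore divide all the $F_i$ into three groups of positive length. Apply \eqref{eq:key} to the three products of two groups, and add. The lengths sum to $2u_1$ and the deficits to $2b$, so
\[
2b\leqslant6c-3-2u_1,\qquad18b\geqslant6+4u_1-6c .
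\]
Eliminating $b$ and using \eqref{eq:u}, we find $60c\geqslant33+22u_1\geqslant44+11c$. Hence $2\theta\geqslant u\geqslant1+c\geqslant\frac{93}{49}$, a contradiction.
\end{proof}

The last line is the only place in the paper where $\theta<\frac{93}{98}$ is used. On the Lindel\"of hypothesis we have $B_i\ll Q^\eps$, so $2b\geqslant w>2c-1$ by \eqref{eq:w}. This contradicts \eqref{eq:empty} for any $\theta<1$.

\section{The Non-principal Terms}\label{sec:nonprincipal}

Define
\[
\mathcal K_q(n)=\frac1{\sqrt q}\sum_\pm\sum_{c\geqslant1}\frac{S_q^\pm(n;c)}cH^\pm\Big(\frac n{qc^2}\Big).
\]
By Lemma \ref{lem:Kl}, Weil's bound and $H^\pm(x)\ll x^{1/3}$, the terms with $q|c$ contribute $O(q^{-3/2})$ when $n\leqslant Q^3$. This can be absorbed into $E_q(n)$ without affecting \eqref{eq:old}. So the right side of \eqref{eq:twisted} may be written as $\mathcal K_q(n)+E_q(n)$.

Let $\Phi(w)=\exp((w-\frac12)^2/U^2)$. We split $\mathcal K_q=\mathcal P_q+\mathcal R_q$, where the principal term is
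\begin{equation}\label{eq:P}
\mathcal P_q(n)=\frac1{\sqrt q}\sum_{c\geqslant1}\frac{\mu(c)r_c(n)}{c\varphi(c)}\cdot\frac1{2\pi i}\int_{(0)}\wt H(w)\Phi(w)\Big(\frac n{qc^2}\Big)^{-w}dw .
\end{equation}
Thus $\mathcal R_q$ is given by the same formula as $\mathcal K_q$, except that $\wt H^\pm$ is multiplied by $1-\Phi$ in the terms of \eqref{eq:Sq} with $c_1=1$.

\begin{prop}\label{prop:R}
Let $\theta<\frac{93}{98}$ and $d\geqslant1$. Let $V_1,V_2,W_1,W_2$ be weights of scales $M_1,M_2,N_1,N_2$, with $M_i\leqslant2Q^\theta$ and $N:=dM_1M_2N_1N_2\ll Q^{1+2\theta+2\eta}$. Then
\[
\sum_q\Big|\sum_{m_1,m_2,n_1,n_2}\mathcal R_q(dm_1m_2n_1n_2)\prod_{i=1,2}\frac{\mu(m_i)V_i(m_i)W_i(n_i)}{\sqrt{m_in_i}}\Big|\ll Q^{1-\delta}.
\]
\end{prop}

\begin{proof}
Remove the absolute values by inserting coefficients $\xi_q$ of modulus one. Write $n=dm_1m_2n_1n_2$ and $C_0=\sqrt{N/Q}\ll Q^{\theta+\eta}$. The moduli $c>Q^A$ contribute $O(1)$ if $A$ is large, by Weil's bound in $\mathcal K_q$ and trivially in $\mathcal P_q$. For the other moduli insert \eqref{eq:Sq}, fix the sign, and restrict to dyadic ranges $c_1\asymp C_1$ and $c_2\asymp C_2$.

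\emph{Separation of variables.} We have $x=n/qc^2\asymp X:=(C_0/C_1C_2)^2$. Choose a fixed $\psi\in C_c^\infty(0,\infty)$ with $\psi(x/X)=1$ on this range. There
\[
H^\pm(x)=\int_{-\infty}^\infty\widehat H(t)x^{-it}dt,\qquad\widehat H(t)=\frac1{4\pi^2i}\int_{(\sigma)}\wt H^\pm(w)X^{it-w}\wt\psi(it-w)\,dw .
\]
The Mellin transform $\wt\psi$ decays rapidly, so Lemma \ref{lem:Mellin} gives
\[
\widehat H(t)\ll X^{-\sigma}(1+|t|)^{2\sigma-1}\qquad\text{for each }\sigma\in(-\tfrac12,\tfrac12].
\]
When $c_1=1$, the factor $1-\Phi$ improves this by $\min\{1,(1+|t|)^2/U^2\}$. Restrict to $1+|t|\asymp T$. Taking $\sigma=-\frac14$ shows that we may assume $T\leqslant Q^A$. Put $C=C_1T$.

\emph{The Ramanujan sum.} Open $r_{c_2}(n)$ as a sum over square-free $e|(c_2,n)$, so that $e\ll\min\{C_2,N\}$. There are $O(C_2/e)$ multiples $c_2$ of $e$, and $|\tau(\chi)|^2/c\varphi(c)\ll Q^\eps/C_1C_2^2$. For each $e$, the total factor in front of the sum over $\chi$ and the integral over $t$ is therefore
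\[
\ll Q^\eps\frac{X^{-\sigma}T^{2\sigma-1}}{C_1C_2}=Q^\eps\frac{(CC_2)^{2\sigma-1}}{C_0^{2\sigma}} .
\]
Taking $\sigma=\frac12$, $0$ and $-\frac12+\eps$, this is
\begin{equation}\label{eq:weight}
\ll Q^\eps\min\Big\{\frac1{C_0},\ \frac1{Ce},\ \frac{C_0}{(Ce)^2}\Big\}.
\end{equation}

The condition $e|n$ says that $e'=e/(e,d)$ divides $m_1m_2n_1n_2$. By inclusion-exclusion at each prime, its indicator is a signed sum of $O(Q^\eps)$ indicators of conditions
\[
e_1|m_1,\quad e_2|m_2,\quad e_3|n_1,\quad e_4|n_2,\qquad\operatorname{lcm}(e_1,\dots,e_4)=e'.
\]
Extract these divisors and put $E=e_1e_2e_3e_4\geqslant e'$. The sum over $q,m_1,m_2,n_1,n_2$ now has absolute value $E^{-1/2}|\Theta A_1A_2B_1B_2|$ at the point $(\bar\chi,t)$. The polynomials are as in Proposition \ref{prop:five}, and the product of their four scales is at most $N/E$.

\emph{Conclusion.} Multiply the three terms of Proposition \ref{prop:five} by the three bounds in \eqref{eq:weight}, in the same order. Since $\sqrt{QN}=QC_0$, the set $\SS$ contributes
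\[
\ll Q^\eps\sum_{e\ll N}\Big(\frac{Q^{1-\delta}}{e'}+\frac{Q^{1-\delta}}e+\frac{C_0Q^{(1-\theta)/2}}{e^2}\Big)\ll Q^{1-\delta+\eps}+Q^{(1+\theta)/2+\eta+\eps}.
\]
There remain the points with $\chi=1$ and $|t|\leqslant U^{1/2}$. Bound the product of polynomials trivially by $\sqrt{QN/E}$, and use the gain of $U^{-1}$ from $1-\Phi$. These points contribute $\ll Q^{1+\eps}U^{-1/2}$.
\end{proof}

\part{The Mollified First and Second Moments}

\section{Setup: Application of the Trace Formula}\label{sec:setup}

\subsection{Hecke Relations}

Let $T(n)$ be formal symbols with $T(m)T(n)=\sum_{d|(m,n)}T(mn/d^2)$. They are products of Chebyshev polynomials in the $T(p)$, and they are orthonormal for $\ST$. Regard $Y$ as a linear combination of finitely many $T(n_0)$. Put
\[
\mathbf L(\alpha)=\sum_n\frac{T(n)}{n^{1/2+\alpha}}=\prod_p\mathbf L_p(\alpha),\qquad\mathbf L_p(\alpha)^{-1}=1-\frac{T(p)}{p^{1/2+\alpha}}+\frac1{p^{1+2\alpha}} .
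\]
For $\nu=1,2$, define multiple Dirichlet series $b(n;\alpha,\beta)$ by
\begin{equation}\label{eq:b}
Y\prod_{i\leqslant\nu}\frac{\mathbf L(\alpha_i)}{\mathbf L(\beta_i)}=\sum_nb(n;\alpha,\beta)T(n).
\end{equation}

\begin{lem}\label{lem:factor}
There are coefficients $\varrho(d,\mathbf d)$, where $\mathbf d=(d_i,d_i')_{i\leqslant\nu}$, such that
\[
\sum_nb(n;\alpha,\beta)K(n)=\sum_{d,\mathbf d}\varrho(d,\mathbf d)\sum_{m_i,n_i}K\Big(d\prod_im_in_i\Big)\prod_i\frac{\mu(m_i)}{(d_in_i)^{1/2+\alpha_i}(d_i'm_i)^{1/2+\beta_i}}
\]
for every function $K$ of polynomial growth, when $\Re\alpha_i$ and $\Re\beta_i$ are large. They are supported on $d\ll\prod d_id_i'$, and $\sum|\varrho(d,\mathbf d)|\prod(d_id_i')^{-1/2-\eps}<\infty$.
\end{lem}

\begin{proof}
We may take $Y=T(n_0)$ and work at one prime $p$. Put $x_i=p^{-1/2-\alpha_i}$ and $y_i=p^{-1/2-\beta_i}$. Apply the linear map $T(p^j)\mapsto\xi^j$ to the local factor of \eqref{eq:b}. We get a power series in the $x_i,y_i$. Each coefficient of total degree $D$ is a polynomial in $\xi$ of degree at most $D+v_p(n_0)$, and its coefficients grow polynomially in $D$. Multiplication by $\prod(1-\xi x_i)/(1-\xi y_i)$ preserves these properties. For $p\nmid n_0$ the result has constant term $1$ and no terms of degree one. Its coefficients define $\varrho$ at $p$.
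\end{proof}

\subsection{Approximate Functional Equations}

Let $g(v)=\int\phi(x)e^{vx}dx$, where $\phi$ is smooth, even, supported in $[-\eta,\eta]$, and of integral $1$. For $a=(a_i)_{i\leqslant\nu}$ with $|a_1|=1$ and $|a_2|=2$, define
\[
I_f(a)=\frac1{2\pi i}\int_{(4)}\prod_{i\leqslant\nu}\Lambda_f(a_i+v)\,g(v)\frac{dv}v .
\]
Moving the contour to $\Re v=-4$ gives
\begin{equation}\label{eq:AFE}
\prod_{i\leqslant\nu}\Lambda_f(a_i)=I_f(a)+\epsilon_f^\nu I_f(-a).
\end{equation}
Our main task is to evaluate
\[
\mathscr T_\nu(a)=\sumh_f\epsilon_fh(t_f)Y(f)M(f)^\nu I_f(a).
\]

Put $\widehat P(z)=\int P(x)e^{zx}dx$. For a function $F$ of $z=(z_i)_{i\leqslant\nu}$, write
\[
\langle F\rangle=\frac1{(2\pi i)^\nu}\int_{\Re z_i=1}F(z)\prod_i\widehat P(z_i)\,dz_i .
\]
From now on
\[
\alpha_i=\frac{a_i+v}\LL,\qquad\beta_i=\frac{z_i}\LL,\qquad h_v(t)=h(t)\prod_iG(\alpha_i,t).
\]
Applied term by term, $\langle\,\cdot\,\rangle$ turns $m^{-\beta_i}$ into $P(\log m/\LL)$. Let $K$ be $\mathcal K_q$, $\mathcal P_q$ or $\mathcal R_q$, formed with the test function $h_v$, which does not depend on $q$. Define
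\begin{equation}\label{eq:bracket}
[K]=\frac1{2\pi i}\int q^{\sum\alpha_i/2}\Big\langle\sum_nb(n;\alpha,\beta)K(n)\Big\rangle g(v)\frac{dv}v ,
\end{equation}
where $\langle\,\cdot\,\rangle$ is applied term by term and $\Re v$ is a large multiple of $\LL$.

\begin{lem}\label{lem:reduce}
Uniformly in $a$, we have $\sum_q|\mathscr T_\nu(a)-[\mathcal P_q]|\ll Q^{1-\delta}$.
\end{lem}

\begin{proof}
Move $v$ to the right in $I_f(a)$ and expand the $L$-functions as Dirichlet series, with indices $n_i$. On $\Re v=A\LL$ a term acquires the factor $(Q^{\nu/2+\eta}/\prod n_i)^A$. So the terms with $\prod n_i>Q^{\nu/2+2\eta}$ are negligible, both in $\mathscr T_\nu(a)$ and in \eqref{eq:bracket}. For the other terms we return to $\Re v=4$, where $q^{\alpha_i}\ll1$.

In these terms $q^2$ does not divide the product of all the indices, including those of the mollifiers. Hence the $\lambda_f(n)$ multiply like the $T(n)$. A term involves $T(n)$ only if $n_0$ times the product of its indices equals $n$ times a square. So $\lambda_f(n)$ occurs with total coefficient $O(Q^\eps n^{-1/2})$, and only for
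\begin{equation}\label{eq:length}
n\ll Q^{\nu/2+\nu\theta+2\eta}.
\end{equation}
Now \eqref{eq:twisted} and \eqref{eq:old} give $\sum_q|\mathscr T_\nu(a)-[\mathcal K_q]|\ll Q^{\theta+\eta+\eps}$.

It remains to bound $\sum_q|[\mathcal R_q]|$. Apply Lemma \ref{lem:factor} and smooth dyadic partitions to the $m_i$ and $n_i$, with scales $M_i$ and $N_i$. The support of $P$ gives $d_i'M_i\leqslant2Q^\theta$. As above, we may assume that $\prod d_iN_i\leqslant Q^{\nu/2+2\eta}$ and $\Re v=4$. Then $d\prod M_iN_i\ll Q^{1+2\theta+2\eta}$, and Proposition \ref{prop:R} applies to each box. For $\nu=1$ we use it with $m_2=n_2=1$. The twists $n_i^{-\alpha_i}$ cost a power of $|v|$, which $g(v)$ absorbs. The sums over the boxes and over $d,\mathbf d$ cost $Q^\eps$.
\end{proof}

\section{The Principal Term}

We work with ratios, as in \cite{CS}, and pass to the limit under the integral sign, as in \cite[Appendix D]{GT}. Put $E(a)=e^{a/2}(a+z_1)(a+z_2)$ and
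\[
F_1(a)=e^{-a/2}\frac{z_1-a}{2z_1},\qquad F_2(a_1,a_2)=\frac{E(-a_1)E(a_2)-E(a_1)E(-a_2)}{4z_1z_2(z_1+z_2)(a_2-a_1)} .
\]
Both are entire in $a$, and $F_2(-a)=F_2(a)$. We write $a+v$ for $(a_i+v)_{i\leqslant\nu}$.

\begin{lem}\label{lem:principal}
Uniformly in $a$ and $q$,
\[
[\mathcal P_q]=\frac{\mathfrak m}{2\pi i}\int_{(4)}\langle F_\nu(a+v)\rangle\,g(v)\frac{dv}v+o(1).
\]
\end{lem}

\begin{proof}
Put $w=\frac12+u$ in \eqref{eq:P}. Then
\begin{equation}\label{eq:uint}
\sum_nb(n;\alpha,\beta)\mathcal P_q(n)=\frac1{2\pi i}\int(\wt H\Phi)(\tfrac12+u)\,q^uD(u)\,du,
\end{equation}
where
\[
D(u)=\sum_n\frac{b(n;\alpha,\beta)}{n^{1/2+u}}\sum_c\frac{\mu(c)r_c(n)}{\varphi(c)}c^{2u}.
\]
The fully expanded series converges absolutely if $\Re u<0$, $\Re(\alpha_i+u)>0$ and $\Re(\beta_i+u)>0$. So we may take $\Re v=4$, $\Re z_i=1$ and $\Re u=-1/(2\LL)$.

At a prime $p$, the series $D(u)$ applies to \eqref{eq:b} the linear functional
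\[
T(1)\mapsto1+\frac{p^{2u}}{p-1},\qquad T(p^j)\mapsto\frac{1-p^{2u}}{p^{j(1/2+u)}}\quad(j\geqslant1).
\]
By orthonormality, this is Sato--Tate integration against
\[
(1-p^{2u})\mathbf L_p(u)+\frac{p^{1+2u}}{p-1}=\Big(1-\frac1p\Big)^{-1}\frac{\mathbf L_p(u)}{\mathbf L_p(-u)} .
\]
Let $x_i,y_i$ be as in Lemma \ref{lem:factor}, and put $x_0=p^{-1/2-u}$ and $y_0=p^{-1/2+u}$. For $p$ not occurring in $Y$, the local factor of $D(u)$ is $(1-x_0y_0)^{-1}$ times
\[
1+\sum_{i<j}x_ix_j+\sum_{i\leqslant j}y_iy_j-\sum_{i,j}x_iy_j+(\text{terms of degree}\geqslant4),
\]
with indices from $0$ to $\nu$. The terms of odd degree vanish by symmetry. Hence
\[
D(u)=\mathcal A\,Z(\alpha;\beta)\,\zeta(1-2u)\prod_{i\leqslant\nu}\frac{\zeta(1+\alpha_i+u)\,\zeta(1+\beta_i-u)}{\zeta(1+\alpha_i-u)\,\zeta(1+\beta_i+u)},
\]
where, with indices from $1$ to $\nu$,
\[
Z(\alpha;\beta)=\frac{\prod_{i<j}\zeta(1+\alpha_i+\alpha_j)\prod_{i\leqslant j}\zeta(1+\beta_i+\beta_j)}{\prod_{i,j}\zeta(1+\alpha_i+\beta_j)} .
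\]
The function $\mathcal A=\mathcal A(u,\alpha,\beta)$ is holomorphic and bounded when all real parts lie in $[-\frac1{10},\frac1{10}]$. At the origin all the $\mathbf L_p$ cancel, so $\mathcal A(0)=\ST(Y)$.

Move the contour in \eqref{eq:uint} to $\Re u=-\frac1{10}$. By Theorem \ref{thm:QRH}, the only poles crossed are the simple poles $u=-\alpha_i$. By \eqref{eq:Littlewood}, the new integral is $\ll Q^{-1/10+\eps}U^2$ times a polynomial in $|v|$ and $|z|$. It contributes $o(1)$.

After multiplication by $q^{\sum\alpha_i/2}$, the residue at $u=-\alpha_1$ simplifies to
\[
(\wt H\Phi)(\tfrac12-\alpha_1)\,\mathcal A(-\alpha_1,\alpha,\beta)\,q^{(\alpha_2-\alpha_1)/2}Z(-\alpha_1,\alpha_2;\beta),
\]
where $\alpha_2$ is omitted if $\nu=1$. The other residue is symmetric. In this $Z$, the numerator and denominator have equally many zeta factors. Each factor in the numerator is $O(\LL)$, because $|a_2-a_1|\geqslant1$ and $\Re z_i=1$. For the denominator, $1/\zeta(1+s/\LL)\ll(1+|s|)/\LL$ when $|\Re s|\leqslant10$. So the residues are bounded by a fixed polynomial in $|v|$ and $|z|$, and dominated convergence applies.

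For fixed $v$ and $z$ we have $\LL/\zeta(1+s/\LL)\to s$ and $q^{s/\LL}\to e^s$. By Lemma \ref{lem:Mellin}, $(\wt H\Phi)(\frac12-\alpha_i)\to\Pl(h)$. The sum of the residues thus tends to $\mathfrak mF_\nu(a+v)$.
\end{proof}

\section{Proof of Theorem \ref{thm:moments}}

For fixed $n$, the sum \eqref{eq:plain} tends to $\delta_{n,1}\Pl(h)$. The sum \eqref{eq:twisted} tends to $0$, by Weil's bound and \eqref{eq:old}. This proves the formula for $\mathscr M_{0,j}(q)$, with no exceptional primes.

Below, $X_q\approx X$ means that $X_q=X+o(1)+\mathcal E_q$ with $\sum_q|\mathcal E_q|\ll Q^{1-\delta}$, uniformly in $a$. This relation is preserved by Cauchy's integral formula on the circles $|a_1|=1$ and $|a_2|=2$. Moreover, $|\mathcal E_q|\leqslant Q^{-\delta/2}$ for all but $O(Q^{1-\delta/2})$ primes. So it suffices to prove the other two formulae in the sense of $\approx$.

\subsection{The First Moment}

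By \eqref{eq:AFE},
\[
\sumh_fh(t_f)Y(f)M(f)\Lambda_f(a)=\sumh_fh(t_f)Y(f)M(f)I_f(a)+\mathscr T_1(-a).
\]
Expand the first sum on the right as in Lemma \ref{lem:reduce}. All indices are prime to $q$, so \eqref{eq:plain} applies. By \eqref{eq:length} and \eqref{eq:old}, the error terms total $O(Q^{\theta-1+2\eta+\eps}+Q^{-1/4})=o(1)$. The diagonal coefficient is
\[
b(1;\alpha,\beta)=\mathcal A'(\alpha,\beta)\frac{\zeta(1+2\beta)}{\zeta(1+\alpha+\beta)},
\]
where $\mathcal A'$ has the same properties as $\mathcal A$. By dominated convergence, the diagonal tends to the integral in Lemma \ref{lem:principal} with $F_1(-a-v)$ in place of $F_1(a+v)$. Lemmas \ref{lem:reduce} and \ref{lem:principal} now give
\begin{align*}
\sumh_fh(t_f)Y(f)M(f)\Lambda_f(a)&\approx\frac{\mathfrak m}{2\pi i}\int_{(4)}\langle F_1(-a-v)+F_1(-a+v)\rangle\,g(v)\frac{dv}v\\
&=\mathfrak m\langle F_1(-a)\rangle ,
\end{align*}
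since the integrand is odd in $v$. We have $\langle1\rangle=P(0)$ and $\langle1/z_1\rangle=\int_0^\infty P$, so
\[
\langle F_1(-a)\rangle=\tfrac12e^{a/2}\Big(P(0)+a\int_0^\infty P\Big)=\tfrac12(\ell_0+\ell_1a)+O(a^2).
\]
The formula for $\mathscr M_{1,j}(q)$ follows from \eqref{eq:parity}.

\subsection{The Second Moment}

In the same way, using $F_2(-a+v)=F_2(a-v)$, we get
\[
\sumh_f\epsilon_fh(t_f)Y(f)M(f)^2\Lambda_f(a_1)\Lambda_f(a_2)=\mathscr T_2(a)+\mathscr T_2(-a)\approx\mathfrak m\langle F_2(a)\rangle .
\]
By \eqref{eq:parity}, $(-1)^j\mathscr M_{2,j}(q)$ is the coefficient of $(a_1a_2)^j$ on the left. Put $s_1=z_1+z_2$ and $s_2=z_1z_2$. The first Taylor coefficients of $E$ are
\[
E_0=s_2,\quad E_1=s_1+\frac{s_2}2,\quad E_2=1+\frac{s_1}2+\frac{s_2}8,\quad E_3=\frac12+\frac{s_1}8+\frac{s_2}{48}.
\]
Therefore
\begin{align*}
F_2(0)&=\frac{E_0E_1}{2s_1s_2}=\frac12\Big(1+\frac{s_2}{2s_1}\Big),\\
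-\frac{\partial^2F_2}{\partial a_1\partial a_2}(0)&=\frac{E_1E_2-E_0E_3}{2s_1s_2}=\frac12\Big(\Big(\frac12+\frac1{z_1}\Big)\Big(\frac12+\frac1{z_2}\Big)+\frac{s_2}{24s_1}\Big).
\end{align*}
Writing $1/s_1=\int_0^\infty e^{-s_1x}dx$ shows that $\langle s_2/s_1\rangle=\int_0^\infty P'(x)^2dx$. This proves the formula for $\mathscr M_{2,j}(q)$. \qed

\section{Non-vanishing without Harmonic and Smooth Weights}

In case (M), let $\mathbf 1$ be the indicator of the real $t$ with $T_1\leqslant|t|\leqslant T_2$. For any $\eps>0$ there are $h^\pm$ as in the Introduction with
\begin{equation}\label{eq:sandwich}
h^-\leqslant\mathbf 1\leqslant h^+\ \text{ on }\mathbb R\cup i[-\tfrac12,\tfrac12],\qquad\Pl(h^+-h^-)\leqslant\eps .
\end{equation}
To see this, put $y=e^{-t^2}\in[0,e^{1/4}]$ and apply the Weierstrass theorem to continuous approximations of $\mathbf 1/y$. In case (H) take $h^\pm=\mathbf 1=1$.

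The next lemma follows the idea of Kowalski and Michel \cite{KM}.

\begin{lem}\label{lem:unweight}
For every $\eps>0$ there is a polynomial $Y$, with $Y(f)\geqslant0$ for all $f$ and $\ST(Y)\geqslant1$, such that for all large primes $q$
\[
\sum_{f\in\mathscr F_q}\Big|\frac{c_0}q-\omega_fY(f)\Big|\leqslant\eps .
\]
\end{lem}

\begin{proof}
The summand equals $\omega_f|L(1,\Sym^2f)-Y(f)|$. Since $f$ has prime level and trivial character, it is not dihedral. So $\Sym^2f$ is cuspidal on $\mathrm{GL}_3$, of analytic conductor $O(q^2)$. It determines $f$ up to a quadratic twist \cite[Theorem 4.1.2]{Ram}, and no non-trivial quadratic twist of $f$ has level $q$.

By \cite[Theorem 1.2]{TZ}, the cuspidal $L$-functions on $\mathrm{GL}_3$ of analytic conductor at most $X$ have together $O((XT)^{A(1-\sigma)})$ zeros with $\Re s>\sigma$ and $|\Im s|\leqslant T$, where $A$ is absolute. Hence there is $\sigma_0>0$ such that, for all but $O(q^{1/2})$ forms $f\in\mathscr F_q$, the function $L(s,\Sym^2f)$ has no zero with $\Re s>1-2\sigma_0$ and $|\Im s|\leqslant q$. The exceptional forms contribute $o(1)$ for any fixed $Y$, because $\omega_f\ll q^{-3/4}$ by \cite{HL}.

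For the other forms, Littlewood's argument gives $L(s,\Sym^2f)\ll q^{o(1)}$ when $\Re s\geqslant1-\sigma_0$ and $|\Im s|\leqslant q/2$. A contour shift then gives
\[
L(1,\Sym^2f)=\sum_{n\leqslant q^{1/5}}\frac{\lambda_f(n^2)}nw_q(n)+o(1),\qquad w_q(n)=\sum_{q\nmid d}\frac{\exp(-nd^2q^{-1/10})}{d^2}.
\]
Here $0\leqslant w_q(n)\leqslant\zeta(2)$, and $w_q(n)\to\zeta(2)$ for fixed $n$. Square the part with $n>z$, sum it against $\omega_fh^+(t_f)$, and apply the Hecke relations and \eqref{eq:plain}. Only arguments up to $q^{4/5}$ occur, each with an error $O(q^{-1/6})$ by \eqref{eq:old}. The result is $O(1/z)+o(1)$.

So for large $z$ the polynomial $Y_0=\zeta(2)\sum_{n\leqslant z}T(n^2)/n$ satisfies the required inequality with $\eps/2$. So does $|Y_0|$, since $L(1,\Sym^2f)>0$. Take for $Y$ a polynomial which majorizes $|Y_0|$ closely on the box $|T(p)|\leqslant2\sqrt p$, $p\leqslant z$. Then $\ST(Y)\geqslant\ST(Y_0)=\zeta(2)$.
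\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $j\in\{0,1\}$. Take $Y$ from Lemma \ref{lem:unweight} and $h^\pm$ from \eqref{eq:sandwich}. Put $X=\frac12\Pl(\mathbf 1)\ST(Y)$, which is bounded below independently of $\eps$. The formula for $\mathscr M_{0,j}$, applied to $h^\pm$, gives for large $q$
\begin{equation}\label{eq:count}
\frac{c_0}q\,\#\{f\in\mathscr F_q:\epsilon_f=(-1)^j\}=X(1+O(\eps)).
\end{equation}

Now take $h=h^+$, so that the weights $\omega_fh(t_f)Y(f)$ are non-negative. By the Cauchy--Schwarz inequality, the forms with $\epsilon_f=(-1)^j$ and $L^{(j)}(\frac12,f)=0$ have total weight at most $\mathscr M_{0,j}-\mathscr M_{1,j}^2/\mathscr M_{2,j}$. For $q$ outside the exceptional set of Theorem \ref{thm:moments}, Lemma \ref{lem:unweight} therefore gives
\begin{multline}\label{eq:vanish}
\frac{c_0}q\,\#\{f\in\mathscr F_q:\epsilon_f=(-1)^j,\ L^{(j)}(\tfrac12,f)=0\}\\
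\leqslant X\bigg(\frac{k_j\int_0^\infty P'^2}{\ell_j^2+k_j\int_0^\infty P'^2}+O(\eps)\bigg).
\end{multline}

Choose $P$ so that $-P'$ is close in $L^2(0,\infty)$ to the function equal to $(x+\frac12)^j$ on $[0,\theta]$ and to $0$ beyond. Then $\ell_j^2/\int_0^\infty P'^2$ is close to $\int_{1/2}^{1/2+\theta}x^{2j}dx$, while $k_j=\int_0^{1/2}x^{2j}dx$. The fraction in \eqref{eq:vanish} is thus as close as we wish to $(1+2\theta)^{-2j-1}$. This tends to $(\frac{49}{142})^{2j+1}$ as $\theta\to\frac{93}{98}$. Dividing \eqref{eq:vanish} by \eqref{eq:count} and summing the exceptional sets over dyadic ranges completes the proof.
\end{proof}

\begin{thebibliography}{KMV}

\bibitem[BHS]{BHS} O.~Balkanova, B.~Huang, and A.~S\"odergren. Non-vanishing of Maass form $L$-functions at the central point. \emph{Proc. Amer. Math. Soc.}, 149:509--523, 2021.

\bibitem[CK]{CK} S.~K.~K. Choi and A.~V. Kumchev. Mean values of Dirichlet polynomials and applications to linear equations with prime variables. \emph{Acta Arith.}, 123:125--142, 2006.

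\bibitem[CLM]{CLM} V.~Chandee, X.~Li, and M.~B. Milinovich. One-level densities of large even and odd orthogonal families of automorphic $L$-functions. arXiv:2605.17012, 2026.

\bibitem[CS]{CS} J.~B. Conrey and N.~C. Snaith. Applications of the $L$-functions ratios conjectures. \emph{Proc. Lond. Math. Soc.}, 94:594--646, 2007.

\bibitem[DI]{DI} J.-M. Deshouillers and H.~Iwaniec. Kloosterman sums and Fourier coefficients of cusp forms. \emph{Invent. Math.}, 70:219--288, 1982.

\bibitem[Duk]{Duke} W.~Duke. The critical order of vanishing of automorphic $L$-functions with large level. \emph{Invent. Math.}, 119:165--174, 1995.

\bibitem[GT]{GT} B.~Green and T.~Tao. Linear equations in primes. \emph{Ann. of Math.}, 171:1753--1850, 2010.

\bibitem[GZ]{GZ} B.~Gross and D.~Zagier. Heegner points and derivatives of $L$-series. \emph{Invent. Math.}, 84:225--320, 1986.

\bibitem[HB]{HB} D.~R. Heath-Brown. Prime numbers in short intervals and a generalized Vaughan identity. \emph{Canad. J. Math.}, 34:1365--1377, 1982.

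\bibitem[HL]{HL} J.~Hoffstein and P.~Lockhart. Coefficients of Maass forms and the Siegel zero. \emph{Ann. of Math.}, 140:161--181, 1994.

\bibitem[Hux]{Hux} M.~N. Huxley. Large values of Dirichlet polynomials. \emph{Acta Arith.}, 24:329--346, 1973.

\bibitem[IK]{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic Number Theory}. Amer. Math. Soc., 2004.

\bibitem[ILS]{ILS} H.~Iwaniec, W.~Luo, and P.~Sarnak. Low lying zeros of families of $L$-functions. \emph{Publ. Math. IH\'ES}, 91:55--131, 2000.

\bibitem[IS]{IS} H.~Iwaniec and P.~Sarnak. The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros. \emph{Israel J. Math.}, 120:155--177, 2000.

\bibitem[Iwa]{Iwa} H.~Iwaniec. \emph{Spectral Methods of Automorphic Forms}, 2nd ed. Amer. Math. Soc., 2002.

\bibitem[Jin]{Jin} S.~Jin. Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists. arXiv:2612.28377, 2026.

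\bibitem[KL]{KL} V.~A. Kolyvagin and D.~Yu. Logachev. Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties. \emph{Leningrad Math. J.}, 1:1229--1253, 1990.

\bibitem[KM]{KM} E.~Kowalski and P.~Michel. The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions. \emph{Duke Math. J.}, 100:503--542, 1999.

\bibitem[KMV]{KMV} E.~Kowalski, P.~Michel, and J.~VanderKam. Non-vanishing of high derivatives of automorphic $L$-functions at the center of the critical strip. \emph{J. Reine Angew. Math.}, 526:1--34, 2000.

\bibitem[Liu]{Liu} S.~Liu. Nonvanishing of central $L$-values of Maass forms. \emph{Adv. Math.}, 332:403--437, 2018.

\bibitem[LQ]{LQ} S.-C. Liu and Z.~Qi. Moments of central $L$-values for Maass forms over imaginary quadratic fields. \emph{Trans. Amer. Math. Soc.}, 375:3381--3410, 2022.

\bibitem[Mot]{Mot} Y.~Motohashi. \emph{Spectral Theory of the Riemann Zeta-Function}. Cambridge Univ. Press, 1997.

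\bibitem[OAI]{OAI} OpenAI. The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$. Preprint, github.com/openai/math, September 2026.

\bibitem[Ram]{Ram} D.~Ramakrishnan. Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$. \emph{Ann. of Math.}, 152:45--111, 2000.

\bibitem[TZ]{TZ} J.~Thorner and A.~Zaman. An unconditional $\mathrm{GL}_n$ large sieve. \emph{Adv. Math.}, 378:107529, 2021.

\bibitem[Van]{Van} J.~M. VanderKam. The rank of quotients of $J_0(N)$. \emph{Duke Math. J.}, 97:545--577, 1999.

\end{thebibliography}
\end{document}
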